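\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\def\F{\mathbb{F}}
\def\cA{\mathcal{A}}
\def\eps{\varepsilon}
\def\qed{$\blacksquare$}
\newcommand{\pf}[1]{\medskip\noindent\textbf{#1.}}

\title{On non-residues in sums of three sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a Dirichlet character $\chi$ of order $k\geq 2$ modulo a prime $p$ takes a single non-zero value on $A+B+C$, where $A,B,C$ are arbitrary subsets of $\F_p$. We prove that $|A||B||C|\leq 1100\,(p-1)/k$. For three sets of equal size, this lowers the threshold for finding a non-residue from $p^{1/2}$ to $p^{1/3}$. At the same scale we obtain a positive proportion of non-residues, also when $a+b+c$ is replaced by a polynomial from a wide class.

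\medskip
\noindent\emph{Keywords:} Dirichlet character, non-residues, sumsets, Stepanov's method

\noindent\emph{MSC:} Primary 11A15, 11L40; Secondary 11B30, 11T06
\end{abstract}

\section{Introduction and Summary}\label{S:intro}

Throughout, $\chi$ is a Dirichlet character of order $k\geq 2$ modulo a prime $p$, and
$$
  d:=(p-1)/k\,.
$$
An element $n\in\F_p$ is a non-residue of $\chi$ when $\chi(n)\notin\{0,1\}$. The basic problem of the subject is to show that a small set with additive structure must contain a non-residue.

For intervals, Burgess~\cite{burgess} proved that $\chi$ is constant on at most $O(p^{1/4}\log p)$ consecutive integers. Using the same method, McGown~\cite{mcgown} bounded the second smallest prime non-residue by $53\,p^{1/4}(\log p)^2$ for $p\geq 10^{19}$. The zero-free half-plane announced in~\cite{openai} replaces the latter bound by a power of $\log p$. These arguments use more than addition. The $L$-function only sees intervals that begin at the origin, and Burgess' method needs the many dilated copies of a short interval that lie inside a long one.

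When a set is only known to be a sumset, progress has stopped at $p^{1/2}$. Karatsuba~\cite{karatsuba} found cancellation in $\sum\chi(a+b)$ when $|A|>p^{1/2+\eps}$ and $|B|>p^\eps$. Hanson~\cite{hanson} did the same for $\sum\chi(a+b+c)$ when all three sets have size $\gg p^{1/2}$. Smaller sets have been treated under hypotheses of small doubling (see~\cite{chang,volostnov}). For the mere existence of a non-residue there is the following result from~\cite{hp}, which we have transferred by a dilation from the kernel of $\chi$ to its cosets.

\begin{theorem}[Hanson--Petridis]\label{T:hp}
Let $A,B\subseteq\F_p$ be non-empty. If $\chi$ takes a single non-zero value on $A+B$, then $|A||B|\leq d$.
\end{theorem}

For three sets this gives $|A+B||C|\leq d$. Since $A+B$ may be hardly larger than $A$, it does not exclude three sets of size comparable to $d^{1/2}$. Our main result is that the third summand always contributes its full size.

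\begin{theorem}\label{T:main}
Let $A,B,C\subseteq\F_p$ be non-empty. If $\chi$ takes a single non-zero value on $A+B+C$, then
$$
  |A||B||C|\leq 1100\,d\,.
$$
\end{theorem}

At the same scale, non-residues occur with positive density.

\begin{theorem}\label{T:density}
For each $\eta>0$ there is a constant $M=M(\eta)$ with the following property. Suppose that $A,B,C\subseteq\F_p$ each have at least $M$ elements and that $|A||B||C|\geq Md$. Then, for every complex number $\zeta$, we have $\chi(a+b+c)\notin\{0,\zeta\}$ for at least
$$
  \left(\frac{k-1}{4k}-\eta\right)|A||B||C|
$$
triples $(a,b,c)\in A\times B\times C$.
\end{theorem}

This yields what appears to be the first non-trivial estimate for a character sum over three arbitrary sets of size $p^{1/2-\eps}$.

\begin{corollary}\label{C:sum}
Let $\chi$ be the Legendre symbol. Under the hypotheses of Theorem~\ref{T:density},
$$
  \left|\sum_{a\in A}\sum_{b\in B}\sum_{c\in C}\chi(a+b+c)\right|
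  \leq\left(\frac34+2\eta\right)|A||B||C|\,.
$$
\end{corollary}

The method extends to polynomial arguments. We call $F\in\F_p[x,y,z]$ \emph{admissible} if it is monic in $z$ and has an irreducible factor that involves both $x$ and $y$ and whose multiplicity is not divisible by $k$.

\begin{theorem}\label{T:poly}
For each $\kappa\geq 1$ there is a constant $M=M(\kappa)$ with the following property. Let $F$ be admissible of total degree $\kappa$. Suppose that $A,B,C\subseteq\F_p$ each have at least $M$ elements and that $|A||B||C|\geq Mp$. Then, for every complex number $\zeta$, we have $\chi(F(a,b,c))\notin\{0,\zeta\}$ for at least $|A||B||C|/(150\kappa^7)$ triples $(a,b,c)\in A\times B\times C$.
\end{theorem}

For a general polynomial $f$, the sequence $\chi(f(n))$ lies outside the scope of Burgess' method, and the arguments based on Weil's bound need intervals of length at least $p^{1/2}$ (see~\cite{fkmrrs}). Since an interval is a sum of three shorter ones, we obtain the following.

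\begin{corollary}\label{C:interval}
For each $\kappa\geq 1$ there is a constant $M'=M'(\kappa)$ with the following property. Let $f\in\F_p[x]$ have degree $\kappa$, and suppose that $f$ is not a constant multiple of a $k$-th power. If $N,H$ are integers with $M'p^{1/3}\leq H\leq p$, then for every complex number $\zeta$ at least $H/(500\kappa^7)$ integers $n\in(N,N+H]$ satisfy $\chi(f(n))\notin\{0,\zeta\}$.
\end{corollary}

These results have two limitations. The saving in Corollary~\ref{C:sum} is a constant factor, and we do not prove that the sum is $o(|A||B||C|)$. Also, for a linear argument on an interval, we do not improve Burgess' exponent $1/4$.

\section{Outline of the Proof}\label{S:outline}

The proof belongs to the circle of ideas around Stepanov's method (see~\cite{stepanov,hbk,hp}). From that method we take the observation that, where $y^d$ is known, its first $h$ derivatives are rational functions of $y$ of degree at most $h$. We also use the classical device of differentiating in order to bound multiplicities in degrees below $p$. A version of this device appears in Lewko's recent proof of the Szemer\'edi--Trotter theorem over arbitrary fields~\cite{lewko}.

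The new step is to apply the first observation twice. One application, along $A$, lowers the relevant degree from $d$ to about $d/|A|$. A second, along $B$, lowers it to about $d/(|A||B|)$. To make this possible we replace the usual auxiliary polynomial with an auxiliary matrix, and we count the points at which its rank drops.

Fix a polynomial $F\in\F_p[x,y,z]$ of total degree $\kappa\geq 1$ that is monic in $z$. Fix non-empty sets $A_1=A$ and $A_2=B$, with $m_1$ and $m_2$ elements, and positive integers $h_1,h_2$.

\begin{definition}
For $i=1,2$ let
$$
  \cA_i:=\F_p[x_i]\Big/\prod_{a\in A_i}(x_i-a)^{h_i+1}\,,
  \qquad
  n_i:=\dim\cA_i=m_i(h_i+1)\,.
$$
Let $\alpha_i\in\cA_i$ be the element congruent to $a$ modulo $(x_i-a)^{h_i+1}$ for every $a\in A_i$. Put $\eps_i:=x_i-\alpha_i$, so that $\eps_i^{h_i+1}=0$. For $0\leq t\leq n_i$, let $V_i(t)\subseteq\cA_i$ be the $t$-dimensional space of polynomials of degree less than $t$.
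\end{definition}

The algebra $\cA:=\cA_1\otimes\cA_2$ is a product of $m_1m_2$ local algebras of equal dimension, indexed by the pairs $(a,b)\in A\times B$. We call these the \emph{blocks} of $\cA$. On the block $(a,b)$ we have $\alpha_1=a$ and $\alpha_2=b$.

Let $w$ be an indeterminate, and define the following elements of $\cA[w]$:
$$
  F_0:=F(\alpha_1,\alpha_2,w)\,,\qquad
  F_1:=F(\alpha_1,x_2,w)\,,\qquad
  F_2:=F(x_1,x_2,w)\,,
$$
$$
  D:=F_0^{h_2}\,,\qquad
  P:=\sum_{j=0}^{h_2}\binom{d}{j}(F_1-F_0)^jF_0^{h_2-j}\,.
$$
Both $D$ and $P$ have degree at most $\kappa h_2$ in $w$. Since $F_1-F_0$ is a multiple of $\eps_2$, the binomial theorem gives
\begin{equation}\label{E:first}
  P\,F_0^d=D\,F_1^d\,.
\end{equation}

\begin{definition}
Fix integers $t_1,t_2$ with $\kappa d\leq t_1\leq n_1$ and $1\leq t_2\leq n_2$, and write $V_i:=V_i(t_i)$. Let $\Phi(w)$ be the matrix, with respect to fixed $\F_p$-bases, of the map
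$$
  \cA\longrightarrow\frac{\cA}{\cA_1\otimes V_2}\oplus\frac{\cA}{V_1\otimes\cA_2}\,,
  \qquad
  g\longmapsto(Dg,\,Pg)\,.
$$
It has $n_1n_2$ columns, and its entries are polynomials in $w$ of degree at most $\kappa h_2$. We also set
$$
  \theta:=\frac{(t_1-\kappa d)\,t_2}{n_1n_2}-\frac{\kappa h_1}{n_2}\,,
$$
and, for $c\in\F_p$,
$$
  \beta(c):=1-\max_{\gamma\in\F_p^\times}
  \frac{\#\{(a,b)\in A\times B: F(a,b,c)^d=\gamma\}}{m_1m_2}\,.
$$
\end{definition}

Two elements of $\F_p^\times$ have the same character value exactly when they have the same $d$-th power. Thus $\beta(c)$ measures how far $\chi(F(a,b,c))$ is from being a non-zero constant on $A\times B$. When it is small, $\Phi(c)$ has a large kernel.

\begin{proposition}\label{P:kernel}
For every $c\in\F_p$ we have $\dim\ker\Phi(c)\geq(\theta-\beta(c))\,n_1n_2$.
\end{proposition}

In the other direction, an expansion at $w=\infty$ shows that $\Phi(w)$ has no kernel at all. We need two versions of this statement.

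\begin{proposition}\label{P:linear}
Let $F=x+y+z$. Suppose that $m_i\geq 2$, $t_i<p$ and $2t_i\leq m_ih_i+1$ for $i=1,2$. Then $\Phi(w)$ is injective over $\F_p(w)$.
\end{proposition}

\begin{proposition}\label{P:general}
Let $F$ be admissible, let $p>2\kappa^2$, and put $K:=2\kappa^3+1$ and $J:=\kappa K$. Suppose that
$$
  t_1=\kappa p\,,\qquad h_1<p\,,\qquad n_1\geq 3Jp\,,
$$
and that
$$
  m_2,h_2>J\,,\qquad t_2+J\leq p\,,\qquad J(t_2+J)\leq(m_2-J)(h_2-J)\,.
$$
Then $\Phi(w)$ is injective over $\F_p(w)$.
\end{proposition}

Comparing the two kinds of information gives the inequality behind all of our results.

\begin{theorem}\label{T:master}
Assume the hypotheses of Proposition~\ref{P:linear} or of Proposition~\ref{P:general}. Then every non-empty $C\subseteq\F_p$ satisfies
$$
  \frac{1}{|C|}\sum_{c\in C}\beta(c)\;\geq\;\theta-\frac{\kappa h_2}{|C|}\,.
$$
\end{theorem}

We prove the propositions in \S\ref{S:props}, the theorems in \S\ref{S:theorems}, and the corollaries in \S\ref{S:corollaries}. The only outside result that we use is Theorem~\ref{T:hp}, and it enters only in the proof of Theorem~\ref{T:main}.

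\section{Proofs of the Propositions}\label{S:props}

\noindent\textbf{Proof of Proposition~\ref{P:kernel}.}
We may assume that $t_2\geq\kappa h_1$, since otherwise $\theta<0$. Substitute $w=c$ throughout, and define
$$
  D^\star:=F_1^{h_1}\,,\qquad
  P^\star:=\sum_{j=0}^{h_1}\binom{d}{j}(F_2-F_1)^jF_1^{h_1-j}\,.
$$
These are polynomials in $x_2$ of degree at most $\kappa h_1$, with coefficients in $\cA_1$. Since $F_2-F_1$ is a multiple of $\eps_1$, we have
\begin{equation}\label{E:second}
  P^\star F_1^d=D^\star F_2^d\,.
\end{equation}

Choose $\gamma$ attaining the maximum in the definition of $\beta(c)$. Call the block $(a,b)$ \emph{good} if $F(a,b,c)^d=\gamma$, and \emph{bad} otherwise. On a good block $F_0,F_1,F_2$ are units, and hence so are $D$, $D^\star$ and $P^\star$. Moreover $F_0^d=\gamma$ there, so that (\ref{E:first}) and (\ref{E:second}) give
\begin{equation}\label{E:key}
  PD^{-1}P^\star=\gamma^{-1}F_2^d\,D^\star
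  \qquad\text{on every good block.}
\end{equation}

Let $W$ be the space of those $v\in\cA_1\otimes V_2(t_2-\kappa h_1)$ that vanish on every bad block and satisfy
\begin{equation}\label{E:W}
  D^\star v\in V_1(t_1-\kappa d)\otimes V_2\,.
\end{equation}
Vanishing on the bad blocks amounts to $\beta(c)n_1n_2$ linear conditions. Since $D^\star v$ lies in $\cA_1\otimes V_2$ in any case, (\ref{E:W}) amounts to $(n_1-t_1+\kappa d)t_2$ linear conditions. Therefore
\begin{align*}
  \dim W
  &\geq n_1(t_2-\kappa h_1)-(n_1-t_1+\kappa d)t_2-\beta(c)n_1n_2\\
  &=(\theta-\beta(c))\,n_1n_2\,.
\end{align*}

Given $v\in W$, let $g\in\cA$ equal $D^{-1}P^\star v$ on the good blocks and $0$ on the bad ones. The map $v\mapsto g$ is linear and injective. We have
$$
  Dg=P^\star v\in\cA_1\otimes V_2\,.
$$
As $F_2^d$ has degree at most $\kappa d$ in $x_1$, we find from (\ref{E:key}) and (\ref{E:W}) that
$$
  Pg=\gamma^{-1}F_2^d\,D^\star v\in V_1\otimes\cA_2\,.
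$$
Hence $g\in\ker\Phi(c)$, and the result follows.~\qed

\medskip
The next two lemmas say that $\alpha_i$ is far from being a function of $x_i$ of low degree. They concern a single algebra $\cA_i$, so we drop the subscript from $A_i$, $x_i$, $\alpha_i$, $\eps_i$, $m_i$, $h_i$ and $V_i(t)$.

\begin{lemma}\label{L:rational}
Suppose that $m\geq 2$, $1\leq t<p$ and $2t\leq mh+1$. Then multiplication by $\alpha$ and multiplication by $\eps$ both induce injective maps $V(t)\to\cA_i/V(t)$.
\end{lemma}

\noindent\textbf{Proof.}
Suppose that $v\in V(t)$ is non-zero and lies in the kernel of either map. Since $\alpha=x-\eps$, in both cases there is a polynomial $u$ of degree at most $t$ with $\alpha v=u$ in $\cA_i$. That is,
$$
  u\equiv av\pmod{(x-a)^{h+1}}\qquad\text{for all }a\in A\,.
$$
It follows that $u'v-uv'=(u-av)'v-(u-av)v'$ is divisible by $(x-a)^h$ for all $a\in A$. Its degree is at most $2t-2<mh$, so it is zero. Thus $u/v$ is a rational function of $x^p$. Its degree is less than $p$, so it is a constant $a_0$. Now $(x-a)^{h+1}$ divides $v$ for every $a\in A$ other than $a_0$, and so
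$$
  \deg v\geq(m-1)(h+1)\geq m(h+1)/2>t\,,
$$
which is a contradiction.~\qed

\begin{lemma}\label{L:wronskian}
Let $J,t$ be positive integers with $m,h>J$, $t\leq p$ and $Jt\leq(m-J)(h-J)$. Then the elements $\alpha^jx^l$, for $0\leq j<J$ and $0\leq l<t$, are linearly independent in $\cA_i$.
\end{lemma}

\noindent\textbf{Proof.}
Suppose that $\sum_{j<J}\alpha^jv_j=0$, where the $v_j$ are polynomials of degree less than $t$, not all zero. Choose a basis $u_1,\dots,u_r$ of their span whose members have distinct degrees, and let $\Omega$ be its Wronskian. The degrees are distinct modulo $p$, so their Vandermonde determinant is non-zero. Comparing leading terms, we see that $\Omega\neq 0$. Also $\deg\Omega<rt\leq Jt$.

The polynomial $\sum_{j<J}a^jv_j$ is zero for fewer than $J$ values of $a$. For every other $a\in A$ it is a non-trivial linear combination of $u_1,\dots,u_r$ that is divisible by $(x-a)^{h+1}$. For such $a$, the Wronskian vanishes at $a$ to order at least $h+1-(r-1)>h-J$. Hence $(m-J)(h-J)\leq\deg\Omega<Jt$, contrary to hypothesis.~\qed

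\medskip
The proofs of the remaining two propositions begin in the same way. Because $F$ is monic in $z$, the elements $F_0$, $F_1$ and $D$ are units in $\cA((w^{-1}))$. By (\ref{E:first}),
$$
  R:=P/D=(F_1/F_0)^d\in 1+w^{-1}\cA[[w^{-1}]]\,.
$$
Suppose that $\Phi(w)g=0$ for some non-zero $g\in\cA\otimes\F_p(w)$. After multiplying $g$ by a power of $w$, we obtain a series
\begin{equation}\label{E:u}
  u:=Dg=u_0+u_1w^{-1}+u_2w^{-2}+\cdots\,,\qquad u_0\neq 0\,,
\end{equation}
such that
\begin{equation}\label{E:member}
  u\in(\cA_1\otimes V_2)[[w^{-1}]]\,,\qquad
  Ru\in(V_1\otimes\cA_2)[[w^{-1}]]\,.
\end{equation}
We must show that no such series exists.

\pf{Proof of Proposition~\ref{P:linear}}
Here
$$
  R=\left(1+\frac{\eps_2}{w+\alpha_1+\alpha_2}\right)^d\,.
$$
Let $R_0$ be the same expression with $\alpha_1$ omitted. Then $R_0$ is a unit of $\cA_2[[w^{-1}]]$, so $R_0^{-1}Ru$ still has its coefficients in $V_1\otimes\cA_2$. A direct expansion gives
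$$
  R_0^{-1}R=1-d\,\alpha_1\eps_2\,w^{-2}+O(w^{-3})\,.
$$
Comparing constant terms in (\ref{E:member}) shows that $u_0\in V_1\otimes V_2$.

The projection $\Pi:\cA\to(\cA_1/V_1)\otimes(\cA_2/V_2)$ annihilates both $u$ and $R_0^{-1}Ru$. Taking the coefficient of $w^{-2}$ in their difference, and noting that $p\nmid d$, we obtain
$$
  \Pi(\alpha_1\eps_2u_0)=0\,.
$$
But on $V_1\otimes V_2$ the map $v\mapsto\Pi(\alpha_1\eps_2v)$ is the tensor product of two maps that are injective by Lemma~\ref{L:rational}. Hence $u_0=0$, contradicting (\ref{E:u}).~\qed

\medskip
For general $F$ the quantity $\kappa d$ can exceed $p$, and then Lemma~\ref{L:rational} is not available for $\cA_1$. We will go further into the expansion, with the help of one more lemma. Define $Q\in\F_p[x,y,z]$ by
\begin{equation}\label{E:Q}
  \partial_y^\kappa\left(F^{-d}\right)=Q\,F^{-d-\kappa}\,.
\end{equation}
Induction on the number of derivatives shows that $Q$ is indeed a polynomial, of total degree at most $\kappa^2$.

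\begin{lemma}\label{L:pole}
Suppose that $F$ is admissible and that $p>2\kappa^2$. If $U_0,U_1\in\F_p(y,z)[x]$ have degree less than $\kappa$ and $QU_0=F^\kappa U_1$, then $U_0=U_1=0$.
\end{lemma}

\noindent\textbf{Proof.}
Let $G$ be an irreducible factor of $F$ that involves $x$ and $y$ and has multiplicity $\mu$ with $k\nmid\mu$. We claim that $p\nmid\mu d+j$ for $0\leq j<\kappa$. If this fails for some $j$, then $\kappa d>p-\kappa>p/2$, and hence $k<2\kappa$. In that case $k(\mu d+j)\equiv jk-\mu\pmod p$ and $0<|jk-\mu|<2\kappa^2<p$, which is a contradiction.

Since $p>\kappa$, the polynomial $\partial_yG$ is non-zero and is not divisible by $G$. In view of the claim, each of the $\kappa$ differentiations in (\ref{E:Q}) raises the order of the pole along $G$ by exactly one. Thus $Q/F^\kappa$ has a pole of order $\kappa$ along $G$. By Gauss' lemma, $G$ remains irreducible in $\F_p(y,z)[x]$, and so $G^\kappa$ divides $U_0$. As $G^\kappa$ has degree at least $\kappa$ in $x$, we get $U_0=0$, and then $U_1=0$.~\qed

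\pf{Proof of Proposition~\ref{P:general}}
Since $h_1<p$, we have $\alpha_1=x_1^p$ in $\cA_1$. Let $e$ be the degree of $F$ in $z$, and put
$$
  \psi(x,y):=\left(w^{-e}F(x,y,w)\right)^{-d}\in 1+w^{-1}\F_p[x,y][[w^{-1}]]\,.
$$
The coefficient of $w^{-r}$ in $\psi^{\pm1}$ has total degree at most $\kappa r$. Introduce indeterminates $X,Y$ and set
$$
  \widetilde R:=\psi(X^p,y)/\psi(X^p,Y)\,.
$$
The substitution
\begin{equation}\label{E:subst}
  X\mapsto x_1\,,\qquad Y\mapsto x_2\,,\qquad y\mapsto\alpha_2
\end{equation}
takes $\widetilde R$ to $R$. Modulo $w^{-K}$, both $\widetilde R$ and $\widetilde R^{-1}$ have degree less than $J$ in each of $X^p$, $Y$ and $y$.

Our first step is to turn (\ref{E:member}) into a statement about polynomials. Writing $u=R^{-1}(Ru)$, we see that $u_0,\dots,u_{K-1}$ lie in $V_1(2Jp)\otimes\cA_2$, and hence in $V_1(2Jp)\otimes V_2$. So modulo $w^{-K}$ the series $u$ is the image of some $\widetilde u\in\F_p[X,Y,w^{-1}]$ with degree less than $2Jp$ in $X$ and less than $t_2$ in $Y$. Modulo $w^{-K}$, the product $\widetilde R\,\widetilde u$ then has degree less than $3Jp$ in $X$, less than $t_2+J$ in $Y$, and less than $J$ in $y$. By the inequality $n_1\geq 3Jp$ and Lemma~\ref{L:wronskian}, the substitution (\ref{E:subst}) is injective on polynomials obeying these bounds, separately in each tensor factor. The second condition in (\ref{E:member}) therefore shows that, modulo $w^{-K}$, the product $\widetilde R\,\widetilde u$ has degree less than $\kappa p$ in $X$.

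Now write
$$
  \frac{\widetilde u}{\psi(X^p,Y)}=\sum_{0\leq j<p}\;\sum_{l\geq 0}X^jY^l\,U_{j,l}(X^p)\,,
  \qquad U_{j,l}\in\F_p[x][[w^{-1}]]\,.
$$
Since $u_0\neq 0$, at least one of the series $U_{j,l}$ is non-zero modulo $w^{-1}$. Call it $U$. By the previous paragraph, there is a polynomial $U_0\in\F_p[x,y,w^{-1}]$ of degree less than $\kappa$ in $x$ such that
$$
  \psi(x,y)\,U\equiv U_0\pmod{w^{-K}}\,,
  \qquad
  U_0\not\equiv 0\pmod{w^{-1}}\,.
$$
Put $U_1:=\partial_y^\kappa U_0$, which also has degree less than $\kappa$ in $x$. From here on we evaluate $F$ and $Q$ at $z=w$. Since $U$ does not involve $y$, we have $(\partial_y^\kappa\psi)\,U\equiv U_1\pmod{w^{-K}}$. Also $F^\kappa\partial_y^\kappa\psi=Q\psi$ by (\ref{E:Q}). Hence
\begin{equation}\label{E:small}
  \deg_w\left(QU_0-F^\kappa U_1\right)\leq\kappa^2-K\,,
\end{equation}
where $\deg_w$ denotes the largest exponent of $w$ that occurs.

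Let $\mathbf{v}$ be the vector formed by the $2\kappa$ coefficients of $U_0$ and $U_1$ as polynomials in $x$. The coefficients of $QU_0-F^\kappa U_1$ form a vector $S\mathbf{v}$, where $S$ is a matrix over $\F_p[y,w]$ whose entries have degree at most $\kappa^2$. By Lemma~\ref{L:pole}, $S$ has a non-zero minor $\Delta$ of size $2\kappa$. Cramer's rule and (\ref{E:small}) show that every entry of $\Delta\mathbf{v}$ has $w$-degree at most
$$
  (2\kappa-1)\kappa^2+\kappa^2-K=-1\,.
$$
This is impossible, because $\deg_w\Delta\geq 0$ and some entry of $\mathbf{v}$ has $w$-degree $0$.~\qed

\section{Proofs of the Theorems}\label{S:theorems}

\noindent\textbf{Proof of Theorem~\ref{T:master}.}
Since $\Phi(w)$ is injective, it has a non-zero minor of size $n_1n_2$. This minor is a polynomial in $w$ of degree at most $\kappa h_2n_1n_2$. It vanishes at $w=c$ to order at least $\dim\ker\Phi(c)$, because after a constant change of basis that many columns are divisible by $w-c$. By Proposition~\ref{P:kernel},
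$$
  \sum_{c\in C}(\theta-\beta(c))\,n_1n_2\leq\kappa h_2n_1n_2\,,
$$
which is the desired inequality.~\qed

\pf{Proof of Theorem~\ref{T:main}}
Suppose that $|A||B||C|>1100\,d$. By Theorem~\ref{T:hp}, the product of any two of the three cardinalities is at most $d$. Hence each of them exceeds $1100$, and $m_1<d/1100$. We take $F=x+y+z$ and
$$
  t_1=2d\,,\quad
  h_1=\left\lceil\frac{4d}{m_1}\right\rceil,\quad
  h_2=\left\lceil\frac{|C|}{16}\right\rceil-1\,,\quad
  t_2=\left\lceil\frac{m_2h_2}{2}\right\rceil.
$$
We have $t_1\leq p-1$ and $t_2\leq m_2|C|\leq d$, so the hypotheses of Proposition~\ref{P:linear} hold.

From $m_1<d/1100$ we get $m_1h_1<4.001\,d$ and $n_1<4.002\,d$. Also $h_2\geq 68$, so that $t_2/n_2\geq 34/69$, and $n_2\geq m_2|C|/16$. Therefore
$$
  \theta=\frac{d}{n_1}\cdot\frac{t_2}{n_2}-\frac{h_1}{n_2}
  \geq\frac{34}{69\cdot 4.002}-\frac{16\cdot 4.001\,d}{|A||B||C|}
  >0.123-0.059>\frac1{16}\,.
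$$
On the other hand, $\beta(c)=0$ for all $c\in C$, so Theorem~\ref{T:master} gives $\theta\leq h_2/|C|<1/16$. This contradiction completes the proof.~\qed

\medskip
For the other two theorems, let $\rho$ denote the proportion of triples in $A\times B\times C$ with $\chi(F(a,b,c))\notin\{0,\zeta\}$. For each $(a,b)$, the polynomial $F(a,b,z)$ has at most $\kappa$ roots. So whenever Theorem~\ref{T:master} applies, it gives
\begin{equation}\label{E:rho}
  \rho\geq\theta-\frac{\kappa(h_2+1)}{|C|}\,.
\end{equation}
We will need $A$ and $B$ not to be too large, and this is easily arranged.

\begin{lemma}\label{L:shrink}
Let $T,q$ be positive integers with $q\geq T^2$. Suppose that $A,B,C$ each have at least $T^3$ elements and that $|A||B||C|\geq T^3q$. Then $A$ and $B$ can be replaced by subsets, without increasing $\rho$, in such a way that
$$
  T\leq m_1,m_2\leq q/T\,,\qquad m_1m_2|C|\geq T^3q/2\,.
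$$
\end{lemma}

\noindent\textbf{Proof.}
Choose independent uniformly random subsets of $A$ and $B$, of sizes $\min(|A|,\lfloor q/T\rfloor)$ and $\min(|B|,\lfloor q/T\rfloor)$. The expected value of the new proportion is $\rho$, so some choice does not increase it. Both sizes are at least $T$. If either set has actually become smaller, then $m_1m_2|C|\geq(q/2T)\cdot T\cdot T^3$.~\qed

\pf{Proof of Theorem~\ref{T:density}}
We may assume that $\eta<1/2$. Let $T$ be an integer that is large in terms of $\eta$, and put $M=T^3$. Implied constants may depend on $\eta$. If $d<T^2$, then $\rho\geq 1-(d+1)/|C|\geq 1-1/T$ and we are done. Otherwise we apply Lemma~\ref{L:shrink} with $q=d$.

Put $r:=\min(k,\lceil 1/\eta\rceil)$, so that $r\geq 2$. We take $F=x+y+z$ and
$$
  t_1=rd\,,\quad
  h_1=\left\lceil\frac{2rd}{m_1}\right\rceil,\quad
  h_2=\left\lceil T^{1/2}\left(1+\frac{h_1}{m_2}\right)\right\rceil,\quad
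  t_2=\left\lceil\frac{m_2h_2}{2}\right\rceil.
$$
Since $h_1\ll q/m_1$, the bounds in Lemma~\ref{L:shrink} give
\begin{equation}\label{E:sizes}
  n_2\ll T^{1/2}(m_2+h_1)\ll\frac{q}{T^{1/2}}\,,\qquad
  \frac{h_1}{n_2}\leq\frac1{T^{1/2}}\,,\qquad
  \frac{h_2+1}{|C|}\ll\frac1{T^{5/2}}\,.
\end{equation}
In particular $t_2<p$. As $t_1\leq kd<p$, the hypotheses of Proposition~\ref{P:linear} hold. Moreover $n_1=2rd+O(d/T)$ and $t_2/n_2=1/2+O(T^{-1/2})$. Thus (\ref{E:rho}) yields
$$
  \rho\geq\frac{r-1}{4r}-O(T^{-1/2})\geq\frac{k-1}{4k}-\frac{\eta}{4}-O(T^{-1/2})\,,
$$
and the result follows on taking $T$ large enough.~\qed

\pf{Proof of Theorem~\ref{T:poly}}
Let $T$ be an integer that is large in terms of $\kappa$, and put $M=T^3$. Implied constants may depend on $\kappa$. We have $p\geq|A|\geq T^3>2\kappa^2$, and we apply Lemma~\ref{L:shrink} with $q=p$. With $J$ as in Proposition~\ref{P:general}, we take
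$$
  t_1=\kappa p\,,\quad
  h_1=\left\lceil\frac{3Jp}{m_1}\right\rceil,\quad
  h_2=\left\lceil T^{1/2}\left(1+\frac{h_1}{m_2}\right)\right\rceil,\quad
  t_2=\left\lfloor\frac{n_2}{2J}\right\rfloor.
$$
Again $h_1\ll q/m_1$, so (\ref{E:sizes}) holds. For large $T$ we have $h_1<p$, $3Jp\leq n_1\leq 4Jp$ and $t_2+J\leq p$. Since $m_2,h_2\geq T^{1/2}$, we also have $m_2,h_2>J$ and
$$
  J(t_2+J)\leq n_2/2+J^2\leq(m_2-J)(h_2-J)\,.
$$
So the hypotheses of Proposition~\ref{P:general} hold. Finally, $t_1-\kappa d\geq\kappa p/2$ and $J\leq 3\kappa^4$. Hence (\ref{E:rho}) gives
$$
  \rho\geq\frac{\kappa}{8J}\cdot\frac1{2J}-O(T^{-1/2})
  \geq\frac1{144\kappa^7}-O(T^{-1/2})\geq\frac1{150\kappa^7}
$$
for large $T$.~\qed

\section{Proofs of the Corollaries}\label{S:corollaries}

\noindent\textbf{Proof of Corollary~\ref{C:sum}.}
Apply Theorem~\ref{T:density} with $k=2$, once with $\zeta=1$ and once with $\zeta=-1$. Each of the values $\pm1$ is then taken on a proportion at least $1/8-\eta$ of the triples. So the average of $\chi(a+b+c)$ has absolute value at most $1-2(1/8-\eta)$.~\qed

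\pf{Proof of Corollary~\ref{C:interval}}
After changing $\zeta$, we may assume that $f$ is monic. Some irreducible factor of $f$ has multiplicity not divisible by $k$, so $F=f(x+y+z)$ is admissible. Let $M$ be the constant of Theorem~\ref{T:poly}, which we may take to be at least $5$, and put $M'=4M$. Then $H\geq 20$, and so
$$
  m:=\lfloor H/3\rfloor\geq 3H/10\geq Mp^{1/3}\,.
$$
Theorem~\ref{T:poly} applies to the sets $A=B=\{0,\dots,m-1\}$ and $C=\{N+1,\dots,N+m\}$, and it supplies at least $m^3/(150\kappa^7)$ triples with $\chi(f(a+b+c))\notin\{0,\zeta\}$. Every sum $a+b+c$ lies in $(N,N+H]$, and each integer arises from at most $m^2$ triples. The number of integers $n$ of the required kind is therefore at least $m/(150\kappa^7)\geq H/(500\kappa^7)$.~\qed

\end{document}
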